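\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,tikz-cd,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exmp}[theo]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathfrak T}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dv}{div}
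\DeclareMathOperator{\nd}{nd}
\DeclareMathOperator{\ur}{ur}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dlog}{dlog}

\title{Zero-cycles on $K3$ surfaces over $p$-adic fields and the formal Brauer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a $K3$ surface with good reduction over a $p$-adic field $k$. We show that the group $A_0(X)$ of zero-cycles of degree $0$ is finite modulo its divisible part, and we compute this finite group whenever the reduction has finite height $h$. It is an explicit quotient of the Galois coinvariants of the Tate module $T$ of the formal Brauer group, and it depends only on the Galois module $H^2(X_{\overline k},\Z_p)$. Its order is bounded in terms of the ramification index of $k$ alone, and its inverse limit over all finite extensions of $k$ is $T\simeq\Z_p^h$. No assumption is made on $p$ or on the Picard rank.

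We deduce that $A_0$ becomes divisible over the maximal unramified extension of $k$, and we show that this fails for every surface with supersingular reduction once $k$ is sufficiently ramified. Finally, for every $K3$ surface over a number field we obtain unconditional local-to-global principles over suitable finite extensions.
\end{abstract}

\maketitle

\section{Introduction}
The Chow group $\CH_0(V)$ of a smooth projective variety $V$ contains the subgroup $A_0(V)$ of classes of degree $0$, which in turn contains the kernel of the Albanese map. For a $K3$ surface $X$ these two subgroups coincide. Over a $p$-adic field $A_0(X)$ has a huge divisible part, and the arithmetic is carried by the quotient $A_0(X)_{\nd}$ of $A_0(X)$ by its maximal divisible subgroup.

Gazaki and Love \cite{GL} studied this quotient for geometrically Kummer surfaces by transferring information from an abelian surface, and they asked what happens when the Picard rank is small. In this article we determine $A_0(X)_{\nd}$ for all $K3$ surfaces with good reduction of finite height. The formal Brauer group takes over the role of the abelian surface.

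\subsection{Results over $p$-adic fields}
Let $k$ be a finite extension of $\Q_p$ with ramification index $e$ and absolute Galois group $G$. The starting point is a conjecture of Colliot-Th\'el\`ene and of Raskind and Spiess.

\begin{conj}[\cite{CT95}, {\cite[3.5.4]{RS}}]\label{localconj}
The Albanese kernel of a smooth projective geometrically connected $k$-variety is finite modulo its maximal divisible subgroup.
\end{conj}

The part prime to $p$ is understood through the work of Saito and Sato \cite{SS10}. For varieties with nonzero $2$-forms, the $p$-part has been obtained from Somekawa $K$-groups. This covers certain products of curves \cite{RS,GLe} and certain $K3$ surfaces of geometric Picard rank at least $18$ \cite{GL}. The finite group has been computed in some of these cases \cite{Hi,GLe,GH,GL}. For other $K3$ surfaces, the wild Brauer classes of Bright and Newton \cite{BN} and of Ambrosi, Newton and Pagano \cite{ANP} give lower bounds.

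We say that $X$ has \emph{good reduction} if it is the generic fiber of a smooth projective $\OO_k$-scheme $\X$. The formal Brauer group $\Phi$ of $\X$ is a formal group of dimension one over $\OO_k$. Its height $h$ is the height of the special fiber $Y$. Either $1\le h\le 10$, or $h=\infty$ and $Y$ is called supersingular. Suppose that $h$ is finite, and put
\[H=H^2_{\text{\'et}}(X_{\overline k},\Z_p(1)),\qquad T=T_p\Phi\simeq\Z_p^h .\]
Then $T$ is a saturated isotropic sublattice of $H$ (Lemma \ref{lattice}). Let
\[L\subset H^1(k,(H/T)(1))\]
be the group of classes whose image in $H^1(k,(H/T^\perp)(1)\otimes\Q_p)$ is crystalline, that is, lies in the Bloch--Kato subgroup $H^1_f$. Local duality identifies $H^2(k,T(1))$ with the coinvariants $T_G$. Our main result is the following.

\begin{theo}[cf.~Theorem \ref{main}]\label{mainintro}
Let $X$ be a $K3$ surface over $k$ with good reduction of finite height. There is an exact sequence
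\[L\xrightarrow{\ \partial\ }T_G\longrightarrow A_0(X)_{\nd}\longrightarrow 0,\]
where $\partial$ is the connecting map of $0\to T(1)\to H(1)\to (H/T)(1)\to0$. As $K$ runs over the finite extensions of $k$, the surjections $T\to A_0(X_K)_{\nd}$ are compatible with norms.
\end{theo}

\begin{cor}[cf.~\S\ref{consequences}]\label{corintro}
Under the same assumptions the following hold.
\begin{enumerate}
\item[(a)] The group $A_0(X)_{\nd}$ depends only on the Galois module $H$.
\item[(b)] It is a $p$-group generated by $h$ elements. If it has an element of order $p^n>1$, then $p^{n-1}(p-1)\le e$. In particular its order is at most $(pe/(p-1))^{10}$, and $A_0(X)$ is divisible if $e<p-1$.
\item[(c)] If $G$ acts trivially on $H/p^n$, then $A_0(X)/p^n\simeq T/p^n\simeq(\Z/p^n)^h$.
\item[(d)] The inverse limit of the groups $A_0(X_K)_{\nd}$ under the norm maps is $T$.
\end{enumerate}
\end{cor}

For Kummer surfaces of products of elliptic curves with good reduction, the groups $\Z/p^n$ and $(\Z/p^n)^2$ found in \cite[\S3.2]{GL} are the cases $h=1$ and $h=2$ of (c). The CM examples given there attain the bound on the exponent in (b).

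Esnault and Wittenberg \cite[\S5]{EW} raised the possibility that $A_0$ of a semistable $K3$ surface is divisible over the maximal unramified extension $k^{\ur}$. In \cite[\S3.3]{GL} this is proved for some Kummer surfaces and is expected for good reduction in general. The answer turns out to depend on the height.

\begin{theo}[cf.~Theorems \ref{finite} and \ref{unram}]\label{dichotomy}
Let $X$ be a $K3$ surface over $k$ with good reduction. Then Conjecture \ref{localconj} holds for $X$, and the following are equivalent.
\begin{enumerate}
\item[(i)] The reduction has finite height.
\item[(ii)] The order of $A_0(X_K)/p$ is bounded as $K$ runs over the finite extensions of $k$.
\item[(iii)] The group $A_0(X_{K^{\ur}})$ is divisible for every finite extension $K/k$.
\end{enumerate}
\end{theo}

For instance, (iii) fails for the Fermat quartic when $p\equiv3\bmod 4$.

The proofs have two steps. In Section \ref{localsection} we identify the characters of $\CH_1(\X)/p^n$ with flat cohomology classes supported on $Y$. Saito and Sato \cite{SS14} showed that distinct classes give distinct characters, and we show that there are no other characters. Here we follow the suggestion of Kerz, Esnault and Wittenberg \cite[\S10]{KEW}, pursued by L\"uders \cite{Lu19,Lu24}, to compare $\CH_1(\X)$ with the $K_2$-cohomology of the thickenings of $Y$. In Section \ref{explicit} we compute the flat cohomology in terms of $\Phi$. That $\Phi$ should govern infinitesimal zero-cycles is an idea of Bloch and Stienstra (see \cite{St}).

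We do not treat bad reduction. In the supersingular case we prove finiteness and a lower bound, but no formula.

\subsection{Weak Approximation for zero-cycles}
Let $X$ be a $K3$ surface over a number field $F$ and let $p$ be an odd prime. A conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito (see \cite[\S1.1]{Wi}) predicts the exactness of the complex
\begin{equation}\label{complex}
\varprojlim_n A_0(X)/p^n\xrightarrow{\ \Delta\ }\prod_{v\nmid\infty}\varprojlim_n A_0(X_{F_v})/p^n\longrightarrow\Hom(\Br(X)\{p\},\Q/\Z).
\end{equation}
Theorem \ref{mainintro} computes the factors at the places of good reduction and finite height. In \cite{GL} exactness is verified, with middle term $\Z/p$, for some CM Kummer surfaces after a ramified base change. Such examples exist for every $K3$ surface.

\begin{theo}[cf.~Theorem \ref{global}]\label{globalintro}
Let $X$ be a $K3$ surface over a number field $F$. For all $p$ in a set of primes of positive density and all $n\geq1$, there are infinitely many finite extensions $F'/F$ such that the complex \eqref{complex} for $X_{F'}$ is exact, with a finite middle term that has $\Z/p^n$ as a quotient and is orthogonal to the Brauer group.
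\end{theo}

The fields $F'$ are constructed together with the global cycles. Over a field given in advance the conjecture remains open.

\subsection{Notation}
We write $\pi$ for a uniformizer of $k$, $\m$ for the maximal ideal of $\OO_k$, and $\kappa$ for the residue field. For an abelian group $B$ we write $B[n]$ and $B/n$ for the kernel and cokernel of multiplication by $n$. For a $\Z_p$-lattice $M$ we put $M_n=M/p^n$, $M_\infty=M\otimes\Q_p/\Z_p$ and $M^\vee=\Hom(M,\Z_p)$. Cohomology with coefficients in $\mu_{p^n}$ is flat cohomology.

\section{The local conjecture}\label{localsection}
In this section $\X$ is a smooth projective $\OO_k$-scheme whose fibers $X$ and $Y$ are geometrically connected surfaces. Let $i:Y\to\X$ be the inclusion, $\eta$ the generic point of $Y$, and $E$ the function field of $\X$. Fix integers
\[n\ge1,\qquad \nu>ne+\frac e{p-1},\qquad N\ge\nu+1 .\]
Let $\KK$ be the Zariski sheaf $K_2(\OO_\X/\pi^N)$ on $Y$, and let $\CH_1(\X)$ be the Chow group of cycles of codimension two.

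\subsection{Background}
We will use the following known results.

\begin{enumerate}
\item[(F1)] Let $\TT_n(r)$ be Sato's $p$-adic \'etale Tate twists. The complex $\TT_n(1)$ computes the flat cohomology of $\mu_{p^n}$, and there is a perfect pairing of finite groups \cite{Sa}
\[H^4(\X,\TT_n(2))\times H^3_Y(\X,\mu_{p^n})\to\Z/p^n .\]
The cycle map $\CH_1(\X)/p^n\to H^4(\X,\TT_n(2))$ is surjective \cite[Theorem 1.3.1]{SS14}. Its dual is an injection
\[\ev:H^3_Y(\X,\mu_{p^n})\to\Hom(\CH_1(\X),\Z/p^n).\]
By the projection formula, the value of $\ev(c)$ on an integral curve is the trace of the pullback of $c$ to its normalization. On classes coming from $H^2(X,\mu_{p^n})$ this is, up to sign, the Brauer--Manin pairing.

\item[(F2)] The complex $\TT_n(2)$ is the syntomic complex $\Z/p^n(2)$ \cite{BM}. If $R$ is the henselization along $\pi$ of the local ring of $\X$ at a point of $Y$, there are natural isomorphisms
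\[H^2(R,\Z/p^n(2))\simeq K_2(R)/p^n,\qquad H^3(R,\Z/p^n(2))\simeq H^3(R/\pi,\Z/p^n(2)),\]
by \cite{LM} and \cite[Theorem 5.2]{AMMN} respectively.

\item[(F3)] The unramified cohomology group $H^0_{\mathrm{Zar}}(Y,\mathcal H^3(\Z/p^n(2)))$ vanishes \cite[Theorem 0.7]{Ka}.

\item[(F4)] The Gersten complex for $K_2$ of every local ring of $\X$ is exact \cite{GiL,Bl}.

\item[(F5)] For a proper ideal $I$ of a local ring $R$, the map $K_2(R)\to K_2(R/I)$ is onto. Its kernel is generated by the Dennis--Stein symbols $\langle a,b\rangle$ with $a\in I$ \cite[III.5.11.1]{We}. If $b$ is a unit, this symbol is $\{1-ab,b\}$. Otherwise it equals $\langle a,(b-1)/(1-a)\rangle$. So the kernel is generated by the symbols $\{u,v\}$ with $u\in1+I$ and $v\in R^\times$.
\end{enumerate}

\subsection{Local symbols}
We will construct a surjection $H^2(Y,\KK)\to\CH_1(\X)/p^n$ from symbols attached to flags in $Y$, in the manner of Kato and Saito \cite{KS86}.

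An integral closed subscheme of $\X$ is \emph{horizontal} if it is flat over $\OO_k$. A horizontal curve contains exactly one closed point, because $\OO_k$ is henselian. Let $D$ be a horizontal prime divisor with normalization $\widetilde D$. A \emph{branch} of $D$ is a generic point $\zeta$ of the special fiber of $\widetilde D$. Each branch lies over the generic point of an integral curve $C\subset Y$. For $\varphi\in k(D)^\times$ we write
\[\varphi\approx1\text{ at }\zeta\quad\text{if}\quad\varphi\in1+\pi^\nu\OO_{\widetilde D,\zeta}.\]
For a closed point $x\in Y$, let $\dv_x(\varphi)\in\CH_1(\X)/p^n$ be the class of the part of $\dv(\varphi)$ formed by the horizontal curves through $x$.

\begin{lem}\label{small}
If $\varphi\approx1$ at every branch lying over a curve through $x$, then $\dv_x(\varphi)=0$.
\end{lem}
\begin{proof}
On $\widetilde D$, let $Z$ be the part of $\dv(\varphi)$ formed by the horizontal curves through the points above $x$. It equals $\dv(\varphi)$ near those points and is zero near all other closed points, so it is a Cartier divisor. Since $\widetilde D$ is normal, $\widetilde D\otimes\OO_k/\pi^\nu$ has no embedded points. The hypothesis therefore shows that $\OO(Z)$ is trivial on this subscheme.

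On the $\pi$-adic completion $\widehat D$ of $\widetilde D$, the class of $\OO(Z)$ thus comes from $H^1(\widehat D,1+\pi^\nu\OO)$. The logarithm shows that the $p^n$-th power map $1+\pi^{\nu-ne}\OO_{\widehat D}\to1+\pi^\nu\OO_{\widehat D}$ is an isomorphism. Since $\Pic(\widehat D)=\Pic(\widetilde D)$, the class of $Z$ is divisible by $p^n$.
\end{proof}

Let $C\subset Y$ be an integral curve and $x\in C$ a closed point. Given $\varphi\in k(D)^\times$, use weak approximation to choose $\varphi'$ with $\varphi'/\varphi\approx1$ at the branches over $C$ and $\varphi'\approx1$ at all other branches. Put
\[[\varphi]_{C,x}=\dv_x(\varphi').\]
By Lemma \ref{small} this is well defined and additive in $\varphi$. It vanishes if $\varphi\approx1$ at the branches over $C$, and in particular if $C\not\subset D$. The same lemma and the relation $\dv(\varphi')\sim0$ give
\begin{equation}\label{sums}
\sum_{C\ni x}[\varphi]_{C,x}=\dv_x(\varphi),\qquad\sum_{x\in C}[\varphi]_{C,x}=-m_C(\varphi)\,[C],
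\end{equation}
where $m_C(\varphi)$ is the coefficient of $C$ in $\dv(\varphi)$. With $\partial_D$ denoting the tame symbol, define
\[s_{C,x}:K_2(E)\to\CH_1(\X)/p^n,\qquad s_{C,x}(a)=\sum_{D\text{ horizontal}}[\partial_Da]_{C,x}.\]
The sum of the cycles $\dv(\partial_Da)$ over all prime divisors $D$, including $D=Y$, is zero. Together with \eqref{sums} this gives the last two of the following properties, and the first is clear.
\begin{enumerate}
\item[(S1)] $s_{C,x}$ vanishes on $K_2(\OO_{\X,C})$.
\item[(S2)] $\sum_{C\ni x}s_{C,x}(a)=0$ for all $a\in K_2(E)$.
\item[(S3)] $\sum_{x\in C}s_{C,x}(a)=0$ for all $a\in K_2(\OO_{\X,\eta})$.
\end{enumerate}
The main point is that these symbols are continuous for the $\pi$-adic topology.

\begin{prop}\label{continuity}
We have $s_{C,x}\{f,u\}=0$ for all $f\in E^\times$ and $u\in1+\pi^{\nu+1}\OO_{\X,\eta}$.
\end{prop}
\begin{proof}
Write $s=s_{C,x}$. The ring $B=\OO_{\X,C}$ is regular local of dimension two. Let $\mathfrak n$ be its maximal ideal.

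\textbf{Step 1.} \emph{Let $w\in1+\pi^\nu\OO_{\X,\eta}$. The nonzero $g\in B$ with $s\{g,w\}=0$ are $\mathfrak n$-adically dense in $B$.}

Let $C_1,\dots,C_t$ be the curves through $x$, other than $C$, for which $w\notin1+\pi^\nu\OO_{\X,C_j}$. By the Chinese remainder theorem we may choose $g$ close to a given element of $B$ and close to $1$ in each $\OO_{\X,C_j}$. Then only components of $\dv(w)$ contribute to $s_{C_j,x}\{g,w\}$, and $g\approx1$ at their finitely many branches over $C_j$. So $s_{C_j,x}\{g,w\}=0$. At any remaining curve $C'\ne C$ through $x$, the function $w$ is a unit and $w\approx1$ at all branches over $C'$. So $s_{C',x}\{g,w\}=0$ as well. Now apply (S2).

\textbf{Step 2.} \emph{Let $b,c,f\in B$ with $b\notin\pi B$, $f\neq0$ and $\pi^m\in(b,f)$. Put $w=1+\pi^{m+\nu}c/b$. Then $s\{f,w\}=0$.}

The ideal $(b,f)$ contains a power of $\mathfrak n$. Choose $g$ as in Step 1 and close to $f$. By Nakayama's lemma the four ideals $(b,f)$, $(bw,f)$, $(b,g)$, $(bw,g)$ are equal, so they all contain $\pi^m$. Let $D\supset C$ be horizontal. If $f$ or $g$ vanishes on $D$, then $b$ divides $\pi^m$ at every branch of $D$ over $C$, so $w\approx1$ there. Such a $D$ contributes neither to $s\{f,w\}$ nor to $s\{g,w\}$. If $b$ or $bw$ vanishes on $D$, then $f$ and $g$ do not, and $g/f\approx1$ at the branches over $C$ once $g$ is close enough to $f$. These finitely many $D$ contribute equally to both symbols. Hence $s\{f,w\}=s\{g,w\}=0$.

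\textbf{Step 3.} Since $B$ is factorial, it suffices to prove the proposition when $f$ is a unit of $B$, is equal to $\pi$, or is a prime element not associated to $\pi$. The first two cases follow from Step 2 with $m=1$.

In the third case put $u_0=1-\pi^{\nu+1}/f$. The Steinberg relation gives $s\{f,u_0\}=(\nu+1)s\{\pi,u_0\}=0$. After multiplying $u$ by a power of $u_0$, we may assume that $u=f_1/f_2$ with $f_1,f_2\in B$ prime to $f$. Choose $m$ with $\pi^m\in(f,f_1)\cap(f,f_2)$. By Step 1 there is a $g$ with $s\{g,u\}=0$ and $g-f\in f\mathfrak n+\pi^{m+\nu}B$. Thus $g=\epsilon fw$ with $\epsilon\in B^\times$, $w=1+\pi^{m+\nu}c/f$ and $c\in B$. We already know that $s\{\epsilon,u\}=0$, and Step 2 gives $s\{w,f_1\}=s\{w,f_2\}=0$. Therefore $s\{f,u\}=0$.
\end{proof}

\begin{prop}\label{rho}
The symbols $s_{C,x}$ induce a surjection $\rho:H^2(Y,\KK/p^n)\to\CH_1(\X)/p^n$, compatible with pullback along finite unramified extensions of $k$.
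\end{prop}
\begin{proof}
For any Zariski sheaf $\mathcal F$ on $Y$, the coniveau spectral sequence gives
\[H^2(Y,\mathcal F)=\coker\Big(\bigoplus_CH^1_C\to\bigoplus_xH^2_x\Big),\]
where $H^1_C=\coker(\mathcal F_C\to\mathcal F_\eta)$ and $H^2_x=\coker(\mathcal F_\eta\to\bigoplus_{C\ni x}H^1_C)$. Take $\mathcal F=\KK/p^n$. By Proposition \ref{continuity} and (F5), $s_{C,x}$ is defined on $\mathcal F_\eta$. Properties (S1), (S2) and (S3) say that these maps descend successively to $H^1_C$, to $H^2_x$ and to $H^2(Y,\mathcal F)$. Each step of the construction commutes with unramified base change.

Let $Z$ be a horizontal curve through $x$. By (F4) we can write $Z=\sum_D\dv(\varphi_D)$ on $\Spec\OO_{\X,x}$. After modifying $(\varphi_D)$ by the tame symbols of some $\{\pi,f\}$, we may assume that $\varphi_Y=1$. For each curve $C\ni x$, (F4) applied to $\OO_{\X,C}$ gives $a_C\in K_2(E)$ with $\partial_Da_C=\varphi_D$ for all $D\supset C$. We may take $a_C=0$ for almost all $C$. Since $\partial_Ya_C=1$, we have $a_C\in K_2(\OO_{\X,\eta})$. By \eqref{sums},
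\[\sum_{C\ni x}s_{C,x}(a_C)=\sum_D\dv_x(\varphi_D)=[Z].\]

Finally, horizontal curves generate $\CH_1(\X)$. Indeed, a curve $C\subset Y$ lies on a horizontal $D$ that is regular at the generic point of $C$, and some function on $D$ has order one along $C$ and order zero at the other branches.
\end{proof}

\subsection{Duality and finiteness}

\begin{theo}\label{duality}
The map $\rho$, the cycle map $\CH_1(\X)/p^n\to H^4(\X,\TT_n(2))$ and the map $\ev$ are isomorphisms.
\end{theo}
\begin{proof}
Let $\varepsilon:Y_{\text{\'et}}\to Y_{\mathrm{Zar}}$ be the change of sites and put $\mathcal R^q=R^q\varepsilon_*i^*\TT_n(2)$. By Gabber's affine base change theorem, the stalks of $\mathcal R^q$ are the groups $H^q(R,\TT_n(2))$ with $R$ as in (F2). Every element of $1+\pi^NR$ is a $p^n$-th power, so $K_2(R)/p^n=K_2(R/\pi^N)/p^n$ by (F5). Hence (F2) gives $\mathcal R^2\simeq\KK/p^n$, and (F2) and (F3) give $H^0(Y,\mathcal R^3)=0$. The Leray spectral sequence and proper base change now yield an injection
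\[H^2(Y,\KK/p^n)\hookrightarrow H^4(Y,i^*\TT_n(2))=H^4(\X,\TT_n(2)).\]
On the other hand, Proposition \ref{rho} and (F1) give surjections
\[H^2(Y,\KK/p^n)\twoheadrightarrow\CH_1(\X)/p^n\twoheadrightarrow H^4(\X,\TT_n(2)).\]
The last group is finite, so both surjections are bijective. The claim for $\ev$ follows by duality.
\end{proof}

\begin{theo}\label{finite}
If $X$ is a $K3$ surface with good reduction, then $A_0(X)$ is the direct sum of a divisible group and a finite $p$-group.
\end{theo}
\begin{proof}
For a prime $\ell\ne p$ we have $A_0(X)/\ell\simeq A_0(Y)/\ell$ \cite[Corollary 0.10]{SS10}. This group vanishes by \cite{KS83}, because $Y$ is geometrically simply connected. It remains to bound the order of $A_0(X)/p^n$ independently of $n$, since $p^nA_0(X)$ is then divisible for large $n$.

By Theorem \ref{duality}, $\varprojlim\CH_1(\X)/p^n=H^4(\X,\Z_p(2))$ is a finitely generated $\Z_p$-module. The Beilinson fiber square \cite[Theorem 6.17]{AMMN} gives an exact sequence
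\[H^3(X,\OO_X\to\Omega^1_X)\to H^4(\X,\Q_p(2))\to H^4(\X\otimes\F_p,\Q_p(2)).\]
The first group is zero because $H^2(X,\Omega^1)=0$. Frobenius acts invertibly on $\Q_p(2)$, so the last group equals $H^4(Y,\Q_p(2))=\Q_p$. Thus $\varprojlim\CH_1(\X)/p^n$ has rank at most one. It surjects onto $\varprojlim\CH_0(X)/p^n\simeq\Z_p\oplus\varprojlim A_0(X)/p^n$, and so the last summand is finite.
\end{proof}

\section{Explicit local structure}\label{explicit}
From now on $X$ is a $K3$ surface with good reduction. We abbreviate $H^q(-,\mu_{p^n})$ to $H^q(-)$. By the Lang--Weil estimates and Hensel's lemma, $X$ has a zero-cycle of degree one.

\subsection{The formal Brauer group and flat cohomology}
For an Artin local $\OO_k$-algebra $A$ with residue field $\kappa$ and maximal ideal $\m_A$, put $\Phi(A)=H^2(Y,1+\m_A\OO_{\X_A})$. Since $H^1(Y,\OO)=H^3(Y,\OO)=0$, this functor is a smooth formal group of dimension one, and its formation commutes with base change \cite[II]{AM}. We write $\Phi(\m)=\varprojlim\Phi(\OO_k/\pi^m)$.

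\begin{lem}\label{sequence}
There is an exact sequence, functorial in $k$,
\[0\to\Phi(\m)[p^n]\to H^2(\X)\to H^2(Y)\to\Phi(\m)/p^n\to H^3(\X)\to H^3(Y)\to0 .\]
\end{lem}
\begin{proof}
The flat cohomology of $\mu_{p^n}$ is the \'etale hypercohomology of $[\G_m\xrightarrow{p^n}\G_m]$. Put $\mathcal U^m=1+\pi^mi^*\OO_\X$. By proper base change, the relative cohomology of $(\X,Y)$ is the hypercohomology of $[\mathcal U^1\xrightarrow{p^n}\mathcal U^1]$ on $Y$. For large $m$ the $p^n$-th power map sends $\mathcal U^m$ isomorphically onto $\mathcal U^{m+ne}$. So we may replace $\mathcal U^1$ by the pro-sheaf $(\mathcal U^1/\mathcal U^m)_m$.

These sheaves are successive extensions of copies of $\OO_Y$. Their cohomology is finite and lies in degrees $0$ and $2$, with inverse limits $1+\m$ and $\Phi(\m)$. The relative cohomology is therefore $\Phi(\m)[p^n]$ in degree $2$, $\Phi(\m)/p^n$ in degree $3$, and zero in higher degrees. Finally $H^1(Y)=0$, because $\kappa$ is perfect and $\Pic(Y)$ is torsion-free.
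\end{proof}

Until \S\ref{maxunr} we assume that $h$ is finite. Then $H^q(Y_{\overline\kappa})=0$ for $q\neq2$, and $H^2(Y_{\overline\kappa})=U_n$, where $U=H^2(Y_{\overline\kappa},\Z_p(1))$ is free of rank $22-2h$ \cite[II.5, II.7.2]{Il}. Put $\overline\X=\X\otimes\OO_{\overline k}$ and $P=\varprojlim_nH^2(\overline\X,\mu_{p^n})$. This is the lattice that Artin and Mazur attach to the enlarged formal Brauer group \cite[IV]{AM}. The role of the classes that extend over $\overline\X$ in the evaluation of Brauer classes was brought out in \cite{ANP}. We prove what we need directly.

\begin{lem}\label{lattice}
We have $H^2(\overline\X)=P_n$ and $H^3(\overline\X)=0$. There are saturated inclusions of Galois modules $T\subset P\subset H$ with $P/T=U$ and $P=T^\perp$. In particular $H/P=T^\vee$.
\end{lem}
\begin{proof}
Take the direct limit of Lemma \ref{sequence} over the finite extensions $K/k$. The points of $\Phi$ over $\overline k$ form a divisible group. So $H^3(\overline\X)=0$, and $H^2(\overline\X)$ is an extension of $U_n$ by $T_n$. It follows that $P$ is an extension of $U$ by $T$ and that $H^2(\overline\X)=P_n$.

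For every $K$ we have $\Pic(\X_{\OO_K})=\Pic(X_K)$ and $\Br(\X_{\OO_K})\subset\Br(X_K)$. Hence $P_n\to H_n$ is injective, and $P$ is saturated in $H$.

We normalize Hodge--Tate weights so that $\Q_p(1)$ has weight $1$. Since $\Phi$ is connected of dimension one, $T\otimes\Q_p$ is irreducible with weights $1,0,\dots,0$ \cite{Ta}. The weight $1$ occurs neither in $T^\vee$ nor in the unramified module $U^\vee$. So the map $T\to P^\vee$ given by the cup product is zero. Thus $P\subset T^\perp$, and both lattices are saturated of rank $22-h$.
\end{proof}

\subsection{Computing the non-divisible part}
The cohomology of $\X$ maps to the Galois hypercohomology of $R\Gamma(\overline\X,\mu_{p^n})$. By Lemma \ref{lattice}, truncation in degrees $\geq2$ gives maps $H^q(\X)\to H^{q-2}(k,P_n)$ for $q=2,3$. The same construction applies to $X$, to $Y$, to relative cohomology and to cohomology with supports, compatibly with the long exact sequences.

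\begin{lem}\label{descent}
The map $H^2(\X)\to P_n^G$ is bijective and the map $H^3(\X)\to H^1(k,P_n)$ is injective.
\end{lem}
\begin{proof}
The sequence of Lemma \ref{sequence} maps to the Galois cohomology sequence
\[0\to T_n^G\to P_n^G\to U_n^G\to H^1(k,T_n)\to H^1(k,P_n)\to H^1(k,U_n).\]
The maps $\Phi(\m)[p^n]\to T_n^G$ and $H^2(Y)\to U_n^G$ are bijective. The map $\Phi(\m)/p^n\to H^1(k,T_n)$ is the Kummer map up to sign, and $H^3(Y)=H^1(\kappa,U_n)\to H^1(k,U_n)$ is inflation. Both are injective. The five lemma gives the result.
\end{proof}

Let $\delta:\Hom_G(T,\Q_p/\Z_p)=(H/P)_\infty^G\to H^1(k,P_\infty)$ be the connecting map. Let $\mathcal E$ be the image of the composition
\[\Phi(\m)\otimes\Q_p/\Z_p\to H^1(k,T_\infty)\to H^1(k,P_\infty).\]

\begin{theo}\label{main}
There is an isomorphism
\[\Hom(A_0(X)_{\nd},\Q/\Z)\simeq\{\chi\in\Hom_G(T,\Q_p/\Z_p):\delta\chi\in\mathcal E\}.\]
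The characters given by the Brauer--Manin pairing correspond to the $\chi$ with $\delta\chi=0$. Dually, $A_0(X)_{\nd}\simeq T_G/\partial L$. The resulting surjections $T\to A_0(X_K)_{\nd}$ are compatible with norms.
\end{theo}
\begin{proof}
By Lemma \ref{lattice}, the cohomology of $\overline\X$ with supports in the special fiber vanishes in degrees $\le2$ and equals $(H/P)_n$ in degree $3$. Put $B_0=\Br(k)[p^n]$. We obtain a diagram with exact rows, commutative up to sign:
\[\begin{tikzcd}[column sep=small]
H^2(\X)\ar[r]\ar[d,"\simeq"]&H^2(X)/B_0\ar[r]\ar[d,"\simeq"]&H^3_Y(\X)/B_0\ar[r]\ar[d]&H^3(\X)\ar[r]\ar[d,hook]&H^3(X)\ar[d,"\simeq"]\\
P_n^G\ar[r]&H_n^G\ar[r]&(H/P)_n^G\ar[r,"\delta"]&H^1(k,P_n)\ar[r]&H^1(k,H_n).
\end{tikzcd}\]
The first and fourth vertical maps are those of Lemma \ref{descent}. The second and fifth are bijective because $k$ has cohomological dimension two and $X_{\overline k}$ has no cohomology in odd degrees. A diagram chase shows that the middle map is injective with image $\delta^{-1}(H^3(\X))$.

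By Theorem \ref{duality}, $H^3_Y(\X)$ is the character group of $\CH_1(\X)/p^n$, and $B_0$ corresponds to the multiples of the degree. The characters of $\CH_0(X)/p^n$ are those that vanish on the curves in $Y$. By (F1), $\ev(c)$ has this property exactly when the image of $c$ in $H^3(Y)$ is orthogonal to $\Pic(Y)$.

Now pass to the direct limit over $n$. The group $H^3(Y,\mu_{p^\infty})$ is dual to $H^2(Y,\Z_p(1))$ \cite[\S1]{Mi}. The latter equals $\Pic(Y)\otimes\Z_p$ by the Tate conjecture, which is known for $K3$ surfaces of finite height in every characteristic (see \cite{NO,IIK}). So $\ev(c)$ factors through $\CH_0(X)$ if and only if $c$ dies in $H^3(Y,\mu_{p^\infty})$. By Lemma \ref{sequence}, this means that the image of $c$ in $H^3(\X,\mu_{p^\infty})\subset H^1(k,P_\infty)$ lies in $\mathcal E$. Together with Theorem \ref{finite} this proves the first assertion. The second is read off from the diagram.

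The cup product identifies $0\to T\to H\to H/T\to0$ with the dual of $0\to P\to H\to H/P\to0$. Under Tate duality $\delta$ is therefore adjoint, up to sign, to
\[\partial:H^1(k,(H/T)(1))\to H^2(k,T(1))=T_G .\]
The image of $\Phi(\m)\otimes\Q_p/\Z_p$ in $H^1(k,T_\infty)$ is that of $H^1_e(k,T\otimes\Q_p)=H^1_f(k,T\otimes\Q_p)$. Its annihilator in $H^1(k,T^\vee(1))$ is the group of classes that are rationally crystalline \cite[3.8, 3.10.1]{BK}. Hence $\mathcal E^\perp=L$, and the annihilator of $\delta^{-1}(\mathcal E)$ is $\partial L$.

Finally let $K/k$ be finite. A class $c$ and its pullback $c_K$ define the same $\chi$. Restriction multiplies local invariants by the degree, so $\ev(c_K)=\ev(c)\circ N_{K/k}$. This gives the compatibility with norms.
\end{proof}

\subsection{Proof of Corollary \ref{corintro}}\label{consequences}
(a) The weights $1$ and $-1$ each occur once in $H\otimes\Q_p$. So $T\otimes\Q_p$ is its only irreducible subrepresentation with weight $1$, and $(H/P)\otimes\Q_p$ is its only irreducible quotient with weight $-1$. Thus the Galois module $H$ determines $T$, $P$ and $L$.

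(b) The group is a quotient of $T\simeq\Z_p^h$. An element of order $p^n$ yields a $G$-invariant surjection $T\to\Z/p^n$. Its kernel $T'$ is the Tate module of a one-dimensional formal group $\Phi'$ over $\OO_k$ isogenous to $\Phi$. The subgroup $T/T'\subset T'_\infty$ gives a point of order $p^n$ in $\Phi'(\m)$. Such a point has valuation at most $e/(p^{n-1}(p-1))$ \cite[IV.6.1]{Si}, and its valuation is at least one.

(c) Every $\chi:T\to\Z/p^n$ extends to a $G$-invariant character of $H$, so $\delta\chi=0$.

(d) The map $T\to\varprojlim_KA_0(X_K)_{\nd}$ is surjective by compactness and injective by (c).\qed

\begin{rem}
By Theorem \ref{main}, the quotient of $A_0(X)_{\nd}$ detected by $\Br(X)$ is the image of $T_G\to H_G$. In particular, if $T$ is a direct summand of the Galois module $H$, then $A_0(X)_{\nd}\simeq T_G$ and the Brauer group detects all of it.
\end{rem}

\begin{exmp}
Let $p\equiv1\bmod4$ and let $X$ be a diagonal quartic with coefficients in $\OO_k^\times$. The reduction is ordinary. The geometric N\'eron--Severi lattice has discriminant $-64$, so the transcendental part of $H$ is a direct summand. The automorphism $x_0\mapsto\sqrt{-1}\,x_0$ splits it into two lines, one of which is $T$. Hence $A_0(X)_{\nd}$ is the cyclic group $T_G$, however ramified $k$ is.
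\end{exmp}

\subsection{The maximal unramified extension}\label{maxunr}
We now allow $h=\infty$. The next result, together with Corollary \ref{corintro}(b), completes the proof of Theorem \ref{dichotomy}.

\begin{theo}\label{unram}
Let $X$ be a $K3$ surface over $k$ with good reduction.
\begin{enumerate}
\item[(a)] If $h$ is finite, then $A_0(X_{k^{\ur}})$ is divisible.
\item[(b)] Suppose that $h=\infty$. Let $r\ge21$, and let $K/k$ be a finite extension with ramification index greater than $p^r$ and residue field $\F_{p^f}$. Then
\[\dim_{\F_p}A_0(X_K)/p\ge(r-20)f-23,\]
and $A_0(X_{K^{\ur}})/p$ is infinite.
\end{enumerate}
\end{theo}
\begin{proof}
(a) We use the norm argument of \cite[\S3.3]{GL}. For finite unramified $k'/k$ the groups $A_0(X_{k'})_{\nd}$ have bounded order by Corollary \ref{corintro}(b), and the norm maps between them are surjective by Theorem \ref{main}. So the norm maps are bijective once $k'$ is large. For such a $k'$, let $k''/k'$ be unramified of degree $|A_0(X_{k'})_{\nd}|$. Restriction to $k''$ followed by the norm is zero on $A_0(X_{k'})_{\nd}$, so restriction is zero. Thus every class becomes divisible over $k^{\ur}$.

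(b) Put $m=p^r+1$ and take $N\geq m$. Let $t$ be a uniformizer of $K$. Since $t^m$ divides $\pi$, the reduction of $\X_{\OO_K}$ modulo $t^m$ is a constant deformation of its special fiber. We replace $k$ by $K$, so that $\KK$ surjects onto $K_2(\OO_Y[t]/t^m)$.

Let $B_r\subset Z_r\subset\Omega^1_Y$ be the usual sheaves of iterated boundaries and cycles \cite[0.2.2]{Il}. The $r$-th power of the Cartier operator $\mathsf C$ gives $Z_r/B_r\simeq\Omega^1_Y$, and $B_r$ is generated by the forms $a^{p^j-1}da$ with $0\le j<r$. Define
\[\beta:K_2(\OO_Y[t]/t^m)\to\Omega^1_Y\]
by applying $\dlog$ and taking the coefficient of $t^{p^r-1}dt$.

\textbf{Claim.} The image of $\beta$ lies between $B_r$ and $Z_r$.

Lift a symbol to $\OO_Y[[t]]$ and write its $\dlog$ as $\sum_jt^j(\alpha_j+\beta_j\wedge\dlog t)$. This form is closed and fixed by $\mathsf C$. So $\beta_{pj}$ is closed and $\mathsf C\beta_{pj}=\beta_j$, which gives $\beta_{p^r}\in Z_r$. For $l=p^{r-j}$, the Dennis--Stein symbol $\langle at^{l-1},t\rangle$ has $\dlog$ equal to $\dlog(1-at^l)\wedge\dlog t$. Its image under $\beta$ is $-a^{p^j-1}da$. This proves the claim.

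Since $H^2(Y,-)$ is right exact, the image of $H^2(Y,\KK/p)$ in $H^2(Y,Z_r)$ contains that of $H^2(Y,B_r)$. We have $B_r\simeq W_r\OO_Y/FW_r\OO_Y$. The formal Brauer group of $Y$ is additive, so $F$ vanishes on $H^2(Y,W_r\OO_Y)$, which has length $r$. Thus $H^2(Y,B_r)$ has dimension $r$ over $\kappa$. As $h^1(Y,\Omega^1)=20$, its image in $H^2(Y,Z_r)$ has dimension at least $r-20$.

Theorem \ref{duality} now gives $\dim_{\F_p}\CH_1(\X)/p\ge(r-20)f$. The curves in $Y$ account for at most $22$ dimensions and the degree for one more, which proves the inequality. Finally, $\rho$ and $\beta$ commute with unramified base change, and the image of $H^2(Y_{\overline\kappa},B_r)$ in $H^2(Y_{\overline\kappa},Z_r)$ is a nonzero $\overline\kappa$-vector space. Passing to the direct limit shows that $A_0(X_{K^{\ur}})/p$ is infinite.
\end{proof}

\section{Weak Approximation for zero-cycles}
Let $X$ be a $K3$ surface over a number field $F$. Fix a finite set $S$ of finite places outside which $X$ has a smooth projective model.

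For $v\in S$, the group $A_0(X_{F_v})$ is $p$-divisible for almost all $p$. This follows from \cite[Theorem 0.3]{SS10} applied to a semistable alteration \cite{dJ}. Let $\Sigma$ be the finite set consisting of these exceptional primes, the prime $2$, the primes below $S$, and the primes that ramify in $F$.

\begin{theo}\label{global}
Let $p\notin\Sigma$ be a prime such that $X$ has reduction of finite height at every place above $p$. Let $v_0\mid p$, and let $K/F_{v_0}$ be a finite extension. There are infinitely many finite extensions $F'/F$, each with a place $w\mid v_0$ satisfying $F'_w\simeq K$, such that for $X_{F'}$ the following hold.
\begin{enumerate}
\item[(a)] The middle term of \eqref{complex} is $A_0(X_K)_{\nd}$.
\item[(b)] The map $\Delta$ is surjective. In particular \eqref{complex} is exact.
\end{enumerate}
\end{theo}

By \cite{BZ}, after a finite extension $X$ has ordinary reduction at a set of places of density one. So the admissible primes contain a set of positive density, and Theorem \ref{globalintro} follows from Corollary \ref{corintro}(c). The proof below adapts the method of Moret-Bailly \cite{MB}.

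\begin{proof}
Write finitely many generators of $A_0(X_K)_{\nd}$ as differences of cycles of subschemes of a common length $r$. We may take $r$ divisible by the degree of a closed point of $X$. Together with a generator of $\OO_K$ over $\OO_{v_0}$, these subschemes define a point $z\in Z(K)$, where
\[Z=(\mathrm{Hilb}^rX)^{s}\times\mathbb P^1\]
for some $s$. The variety $Z$ has a smooth projective model outside $S$ and an $F$-point. The point $z$ extends to a closed immersion of $\Spec\OO_K$ into the model over $\OO_{v_0}$. Classes of zero-cycles modulo an integer are locally constant \cite[Lemme 1.8]{Wi}, so any $K$-point near $z$ also gives generators.

We first cut $Z$ down to a curve. By Poonen's Bertini theorem with Taylor conditions \cite{Po}, in each large degree and for each $v\mid p$ there is a hypersurface section that is smooth over $\OO_v$. For $v=v_0$ we may require it to contain $\Spec\OO_K$, whose special fiber is curvilinear. For $v\in S$ choose a smooth section through an $F_v$-point. Approximate these sections by one defined over $F$, move $z$ slightly, and repeat. We obtain a smooth geometrically connected curve $C\subset Z$ that contains $z$, is smooth over $\OO_v$ for $v\mid p$, and has $F_v$-points for $v\in S$.

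Let $m$ be large and sufficiently divisible. We choose reduced divisors $D_v\in|\OO_C(m)|(F_v)$ as follows.
\begin{itemize}
\item For $v\mid p$ with $v\neq v_0$, the divisor $D_v$ is \'etale over $\OO_v$.
\item The divisor $D_{v_0}$ is the sum of $z$ and a divisor \'etale over $\OO_{v_0}$.
\item For $v\in S$, the divisor $D_v$ is a sum of distinct $F_v$-points.
\end{itemize}
The first two choices are possible by \cite{Po}. The third is possible because $\Pic^0(C_{F_v})$ is profinite and the classes of sums of sufficiently many distinct points fill a nonempty open set (see \cite[\S3]{MB}).

The generic member of $|\OO_C(m)|$ is irreducible. Hilbert's irreducibility theorem with weak approximation therefore gives a closed point of $C$ in this linear system that is close to every $D_v$. Let $F'$ be its residue field, whose degree grows with $m$. By Krasner's lemma the places of $S$ split completely in $F'$, one place $w\mid v_0$ has completion $K$, and all other places above $p$ are unramified over $\Q_p$.

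The factors of \eqref{complex} away from $w$ vanish. Above $S$ this holds because $p\notin\Sigma$. Above $p$ it follows from Corollary \ref{corintro}(b), and at the remaining places from Theorem \ref{finite}. This proves (a). Our point of $Z(F')$ is $w$-adically close to $z$, so it provides zero-cycles on $X_{F'}$ that generate $A_0(X_K)_{\nd}$. This proves (b).
\end{proof}

\end{document}
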